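# The top degree cohomology of M. Kontsevich's odd graph complex and the classical Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the top degree cohomology of M. Kontsevich's odd graph complex in all loop orders, after inverting one element. This cohomology is P. Vogel's algebra $\Lambda$. We show that its localization is the ring of functions on the three families $\mathfrak{sl}_N$, $\mathfrak{osp}_N$ and $D(2,1;\alpha)$, with finitely many members removed. In particular, Vogel's conjecture on the generators of $\Lambda$ holds up to torsion. For graphs with any number of legs, we show that the common kernel of the $\mathfrak{gl}_N$ and $\mathfrak{so}_N$ weight systems is torsion. Hence all connected Jacobi diagrams with an odd number of symmetrized legs are torsion.

## 1. Introduction

The graph complexes $\mathsf{GC}_n$ were introduced by M. Kontsevich. By a theorem of T. Willwacher [W1], they control the homotopy derivations of the $E_n$ operads. Up to regrading they depend only on the parity of $n$. Their cohomology is best understood at its lower end. There $H^0(\mathsf{GC}_2)$ is the Grothendieck–Teichmüller Lie algebra [W1], which is now known to be free [OA, W2].

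This paper is about the upper end. The top cohomology $H^{-3}(\mathsf{GC}_3)$ is the space of connected trivalent graphs modulo the AS and IHX relations. It is dual to the primitive finite type invariants of homology spheres, and its version with legs plays the same role for knots [BN]. P. Vogel [V1] identified it with a commutative algebra $\Lambda$, in which loop order $g$ has degree $g-2$. To describe $\Lambda$ is Problem 10.11 of [Oh].

To state what is known, let $S=\mathbb Q[\alpha,\beta,\gamma]^{S_3}$ and put
$$t=\alpha+\beta+\gamma,\qquad \omega=(t+\alpha)(t+\beta)(t+\gamma),$$
$$P_{sl}=\prod(\alpha+\beta),\qquad P_{osp}=\prod(\alpha+2\beta),\qquad P_{exc}=\prod(3\alpha-2t).$$
The products run over $S_3$-orbits and have degrees $3,6,3$. There is a homomorphism
$$\varphi\colon S_0:=\mathbb Q[t]+\omega S\to\Lambda$$
which kills $t\omega P_{sl}P_{osp}P_{exc}$ [V1, Kn]. Vogel conjectured that $\varphi$ is onto. This has been checked in degrees $\le 12$ [Kn]. Our first result determines all of $\Lambda$ up to torsion. We omit $\varphi$ from the notation when $S_0$ acts on graphs.

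**Theorem 1.1.** *There is a homogeneous polynomial $\Delta\in\omega S$, prime to $tP_{sl}P_{osp}P_{exc}$, such that $\varphi$ induces an isomorphism*
$$H^{-3}(\mathsf{GC}_3)[\Delta^{-1}]\cong\Lambda[\Delta^{-1}]\cong S[\Delta^{-1}]\,/\,(t\,P_{sl}P_{osp}).$$

The three factors define the curves in Vogel's plane $\operatorname{Proj}S$ that belong to $D(2,1;\alpha)$, $\mathfrak{sl}_N$ and $\mathfrak{so}_N$. Inverting $\Delta$ removes finitely many points from them.

The second result concerns the $\Lambda$-module $F(n)$ of connected trivalent graphs with $n$ numbered legs, modulo AS and IHX. Every metric Lie algebra turns an element of $F(n)$ into an $n$-linear form.

**Theorem 1.2.** *One may choose $\Delta$ in Theorem 1.1 such that the following holds for all $n\ge3$. If a homogeneous $D\in F(n)$ vanishes on $\mathfrak{gl}_N$ and on $\mathfrak{so}_N$ for all $N$, then $t\Delta^mD=0$ for some $m$.*

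Thus the weight systems given by surfaces detect everything that is not torsion. Rational Vassiliev invariants fail to distinguish a knot from its inverse exactly if all diagrams with an odd number of symmetrized legs vanish. This vanishing has been proved in low loop orders [MO, Ku]. In all loop orders we obtain the following.

**Corollary 1.3.** *If $n$ is odd and $D\in F(n)$ is symmetric in its legs, then $t\Delta^mD=0$ for some $m$.*

**Remark 1.4.** The torsion is not zero [V1, Li], so Theorem 1.2 fails without localization. We do not determine the torsion. In particular, Vogel's conjecture and the vanishing of odd diagrams remain open before localization.

**Remark 1.5.** The factor $P_{exc}$ is absent from Theorem 1.1, so Vogel's relation does not generate the kernel of $\varphi$. As a by-product, the family of characters predicted by P. Deligne's exceptional series [D, MST] does not exist. Two related series were shown to be finite by a computer calculation in [We].

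**Remark 1.6.** Vogel and B. Patureau-Mirand [V1, PM] studied the quotient of $\Lambda$ seen by simple Lie superalgebras, which gives a lower bound. The new content here is the matching upper bound. We show that one can adjoin a long root $\mathfrak{sl}_2$-triple to the universal metric Lie algebra without losing information, and that the triple forces a classical structure. No semisimplicity or finiteness is assumed.

Several ingredients have precedents. The spectral study of the ladder operator goes back to [V2], and related ladder identities appear in [Kn]. For simple Lie algebras, formula (4.3) is the dimension formula of Landsberg and Manivel [LM]. Identity (4.1) is standard for extremal elements [CSUW]. The tensor calculus of Section 5 is in the spirit of Cvitanović [Cv] and Rost [Ro].

### 1.1. Structure of the paper

Section 2 fixes notation and states the results of Vogel and Kneissler that we use. Section 3 shows that the ladder operator is algebraic. The $\mathfrak{sl}_2$-triple is adjoined in Section 4, and its centralizer is determined in Section 5. The main theorems are proved in Section 6, and Section 7 contains applications. One trace computation is deferred to Appendix A.

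## 2. Notation and Conventions

### 2.1. Vogel's algebra

We work over $\mathbb Q$. Graphs in $F(n)$ have at least one trivalent vertex, and $\Lambda$ is the totally antisymmetric part of $F(3)$. Let $t\in\Lambda$ be the triangle. Let $x_n\in\Lambda$ be the ladder with $n$ rungs, with the two ends of one rail joined at a new vertex. Signs are chosen so that $x_0=0$, $x_1=2t$ and $x_2=t^2$, and so that the Casimir operator is $2t$. Write
$$p(x)=(x-\alpha)(x-\beta)(x-\gamma)=x^3-tx^2+sx-r.$$
Define $\tau_n\in S$ by $\tau_0=-1$, $\tau_1=3t$, $\tau_2=t^2$ and
$$\tau_{n+3}-t\tau_{n+2}+s\tau_{n+1}-r\tau_n+2r(2t)^n=0.\tag{2.1}$$
In particular $\tau_3=7t^3-3\omega$.

**Theorem 2.1** (Vogel, Kneissler [V1, Kn]).

1. *Insertion at a trivalent vertex does not depend on the vertex. It makes $\Lambda$ a graded commutative algebra and $F(n)$ a $\Lambda$-module. One has $F(1)=0$. The modules $F(0)$ and $F(2)$ are free of rank one, on the theta graph and the bubble.*
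2. *The $\tau_n$ generate $S_0$, and there is a graded homomorphism $\varphi\colon S_0\to\Lambda$ with $\varphi(\tau_n)=2x_n-t^n$.*
3. *One has $\varphi(t\omega P_{sl}P_{osp}P_{exc})=0$.*
4. *The families $\mathfrak{sl}_N$, $\mathfrak{so}_N$ and $D(2,1;\alpha)$ define graded homomorphisms from $\Lambda$ to polynomial rings in two variables, of degrees $(1,2)$, $(1,1)$ and $(2,3)$ respectively. Their compositions with $\varphi$ are the restrictions to $P_{sl}=0$, $P_{osp}=0$ and $t=0$.*

Note that $\Lambda[\omega^{-1}]$ is an $S$-algebra.

### 2.2. The universal Lie algebra

A *tensor category* is a cocomplete abelian $\mathbb Q$-linear symmetric monoidal category whose tensor product preserves colimits. A *metric Lie algebra* in it is an object $\mathfrak g$ with a symmetric self-duality $(\,,\,)$ and an invariant Lie bracket.

We write morphisms as formulas in variables. A formula that is polynomial in a variable stands for its polarization. A sum over dual bases $b_i,b^i$ stands for the copairing, and $\mathrm{ad}_i=\mathrm{ad}_{b_i}$, $\mathrm{ad}^i=\mathrm{ad}_{b^i}$. Traces and dimensions are categorical. *Base change* to a commutative algebra means passing to its modules. It is faithful if the unit of the algebra has a retraction.

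Let $R$ be a commutative $\Lambda[\omega^{-1}]$-algebra and let $d\in R$. Consider the $R$-linear category of possibly disconnected trivalent graphs with legs, modulo AS, IHX and the following relations:

- inserting $\lambda\in\Lambda$ at a vertex is multiplication by its image in $R$;
- a bubble equals $2t$ times an edge;
- a circle equals $d$.

Let $\mathcal D$ be its category of $R$-linear presheaves, with Day convolution. This is a tensor category, and it contains a tautological metric Lie algebra $\mathfrak g$.

**Lemma 2.2.** *In $\mathcal D$ one has $\operatorname{End}(\mathbf 1)=\operatorname{End}(\mathfrak g)=R$. For $n\ge 3$, the module $F(n)\otimes_\Lambda R$ is a direct summand of $\operatorname{Hom}(\mathfrak g^{\otimes n},\mathbf 1)$. The bracket generates a free $R$-module.*

*Proof.* Each relation changes a single connected component and preserves its set of legs. By Theorem 2.1(1), closed components become scalars, and the components with two legs give a free module on the edge. On the other components the bubble relation follows from the insertion relation. So the Hom space is a sum, over partitions of the legs, of tensor products of the resulting modules. The last claim holds because $\Lambda$ is a direct summand of $F(3)$. ∎

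## 3. A polynomial identity for the ladder operator

### 3.1. Crossing

We regard $\mathfrak g\otimes\mathfrak g=\mathsf{Sym}\oplus\mathsf{Skew}$ as matrices, with $(a\otimes b)x=(b,x)a$. The ladder operator is
$$\Psi(M)=\sum\mathrm{ad}_i\,M\,\mathrm{ad}^i .$$
It is equivariant and self-adjoint, and the Casimir operator on matrices is $4t-2\Psi$. Invariance and the Jacobi identity give
$$\Psi(a\otimes b)=\mathrm{ad}_a\mathrm{ad}_b,\qquad (a,\Psi(M)b)=\operatorname{tr}(\mathrm{ad}_aM\,\mathrm{ad}_b),$$
$$\Psi(M)=\tfrac12\sum\mathrm{ad}_i\operatorname{tr}(\mathrm{ad}^iM)\quad\text{for }M\in\mathsf{Skew}.\tag{3.1}$$

The *crossing* of an operator $Y(M)=\sum M_j\operatorname{tr}(N_jM)$ is $Y^\times(M)=\sum M_jMN_j$. Crossing is an involution, and
$$(\Psi Y^\times)^\times(M)=\sum\mathrm{ad}_i\,Y(\mathrm{ad}^iM).\tag{3.2}$$

Let $Y$ be an equivariant self-adjoint operator on $\mathsf{Sym}$, extended by zero on $\mathsf{Skew}$. Put $\mathsf CY=2Y^\times|_{\mathsf{Sym}}$. In terms of the form $Y(a,b;c,d)=(a,Y(c\otimes d)b)$, this reads
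$$\mathsf CY(a,b;c,d)=Y(a,c;b,d)+Y(a,d;b,c).$$
Thus $(1+\mathsf C)Y$ is totally symmetric, and $\mathsf C^2=\mathsf C+2$.

Let $U(M)=\operatorname{tr}(M)1$. Let $\mathcal E=R[\Psi]+RU$, regarded as operators on $\mathsf{Sym}$. Put $\Psi'=2t-\Psi$ and $\nu=\Psi\Psi'$. By (3.1) and the definition of $x_n$, every $Y\in\mathcal E$ satisfies
$$Y^\times(\mathrm{ad}_x)=\tfrac12\tau(Y)\,\mathrm{ad}_x,$$
where $\tau$ is $R$-linear, $\tau(\Psi^n)=\tau_n$ and $\tau(U)=2$.

**Lemma 3.1.** *One has $\mathsf C1=1+U$ and $\mathsf CU=2$. For $Y\in\mathcal E$,*
$$\mathsf C(\Psi Y)=\Psi'(\mathsf CY-Y)+\tau(Y)\Psi,\tag{3.3}$$
$$\mathsf C(\nu Y)=\nu\,\mathsf CY+\tau(\Psi'Y)\Psi-\tau(Y)\nu.\tag{3.4}$$

*Proof.* The first two formulas are immediate. For symmetric $M$, the right side of (3.2) equals $\frac12\sum\mathrm{ad}_i[\mathrm{ad}^i,YM]=\frac12\Psi'YM$. The operator $\Psi Y^\times$ equals $\frac12\Psi\,\mathsf CY$ on $\mathsf{Sym}$ and $\frac12\tau(Y)\Psi$ on $\mathsf{Skew}$. By (3.1), the crossing of $\Psi|_{\mathsf{Skew}}$ is $\frac12\Psi$. Hence
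$$\mathsf C(\Psi\,\mathsf CY)+\tau(Y)\Psi=2\Psi'Y.$$
The same argument applies to $\mathsf C^{-1}Y=\frac12(\mathsf CY-Y)$. Its value of $\tau$ is $-\tau(Y)$, because the crossing of a totally symmetric form kills $\mathsf{Skew}$. This gives (3.3). Applying (3.3) twice gives (3.4). ∎

Put
$$X=p(\Psi)+rU,\qquad \mathcal J=R[\Psi]X.$$
The operator $X$ vanishes for simple Lie algebras, but it need not vanish in $\mathcal D$. By (2.1) we have $\tau(\mathcal J)=0$. By (3.3) we have $\mathsf C\Psi^2=2\Psi^2-t\Psi$, and $\mathsf C$ acts by $-1$ on $1-U$, on $\Psi$ and on $\Psi^3-t\Psi^2$. So $\mathsf CX=-X$, and $\mathcal J$ is stable under $\mathsf C$. As operators on $\mathcal J$,
$$\mathsf C\Psi=\Psi'(\mathsf C-1),\qquad \mathsf C\Psi\mathsf C=2\Psi',\qquad \mathsf C\nu=\nu\mathsf C.\tag{3.5}$$

### 3.2. An identity with seven legs

On multilinear functions of symmetric matrices $M_1,M_2,M_3$, let $\Psi_i$ denote precomposition with $\Psi$ in the $i$-th argument. Put $\delta=\prod_{i<j}(\Psi_i-\Psi_j)$.

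**Lemma 3.2.** *The operator $\delta\cdot(\Psi_1+\Psi_2+\Psi_3-t)$ kills $E=\operatorname{tr}(\mathrm{ad}_xM_1M_2M_3)$.*

*Proof.* We first show that $\delta$ kills $\Theta=\operatorname{tr}(M_1M_2M_3)$. Evaluate on $a\otimes a$, $b\otimes b$, $c\otimes c$, and let $\Theta'=(a,[b,c])^2$. Let $s_a$ be the square norm of $[a,[b,c]]$, and define $s_b,s_c$ cyclically. Then $\Psi_1\Theta'=-s_a$, and the Jacobi identity gives
$$\Psi_2\Psi_3\Theta=(a,\mathrm{ad}_b^2\mathrm{ad}_c^2a)=\tfrac12(s_b+s_c-s_a)+([a,b],[[b,c],[c,a]]).$$
So $\Psi_2\Psi_3\Theta-\Psi_1\Theta'$ is symmetric in the three arguments. Apply $\Psi_2-\Psi_3$ and sum cyclically. This gives $\delta\Theta=0$.

Next,
$$\operatorname{tr}(\mathrm{ad}_x(M_1M_2+M_2M_1)M_3)=\Theta(M_1,M_2,[M_3,\mathrm{ad}_x]),$$
and $\delta$ kills this. The same holds with the anticommutator in the last two places. So after applying $\delta$, reordering the three factors in $E$ only changes the sign.

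Let $C_{ij}$ be the Casimir operator of the diagonal action on $M_i\otimes M_j$. It commutes with all $\Psi_l$. By (3.1), $\Psi_1-\Psi_2$ kills $\Psi([M_1,M_2])$. Hence $C_{12}$ acts on $\delta E$ by $4t$. After reordering we see that the same holds for $C_{13}$ and $C_{23}$.

The sum of the $C_{ij}$ is the total Casimir operator plus the three individual ones. The total one acts by $2t$, since $E$ is an equivariant map to $\mathfrak g$. So $12t=2t+\sum(4t-2\Psi_i)$ on $\delta E$. ∎

**Proposition 3.3.** *On $\mathsf{Sym}$ one has $\Psi(\Psi-2t)(3\Psi-4t)\,p(\Psi)=0$.*

*Proof.* Let $Z=\sum M_j\operatorname{tr}(N_j\,\cdot)\in\Psi R[\Psi]$ and $Y=\sum M'_l\operatorname{tr}(N'_l\,\cdot)\in\mathcal J$. Since $\tau(Y)=0$, the operator $\Psi Z^\times Y^\times$ vanishes on $\mathsf{Skew}$. Hence
$$\Gamma(Z,Y):=\mathsf C(\Psi\cdot\mathsf CZ\cdot\mathsf CY)$$
is $8$ times the restriction to $\mathsf{Sym}$ of
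$$(\Psi Z^\times Y^\times)^\times\colon M\mapsto\sum\mathrm{ad}_iM_jM'_l\operatorname{tr}(\mathrm{ad}^iMN'_lN_j).$$
Let $\xi,\eta,\zeta$ act on the bilinear map $\Gamma$ by multiplying $Z$, $Y$ and the value, respectively, by $\Psi$. Lemma 3.2 gives
$$(\xi-\eta)(\xi-\zeta)(\xi+\eta+\zeta-t)(\eta-\zeta)\Gamma=0.\tag{3.6}$$

The recursion (3.3) expresses $\mathsf CZ$ as a polynomial in $\Psi$. Using $\Psi^2=2t\Psi-\nu$, write $\Psi\cdot\mathsf CZ=a_Z+b_Z\Psi$ with $a_Z,b_Z$ polynomials in $\nu$. By (3.5),
$$\Gamma(Z,Y)=a_Z\mathsf CY+2(a_Z+b_Z\Psi')Y.$$
Thus $(\eta-\zeta)\Gamma=a_Z\kappa Y$, where $\kappa=\mathsf C\Psi-\Psi\mathsf C$.

Since $\mathsf C$ commutes with $\nu$ on $\mathcal J$, we have $\kappa\Psi=\Psi'\kappa$. So the first three factors in (3.6) act as $(\xi^2-2t\xi+\nu)(\xi+t)$. Take $Z=\Psi$ and $Y=X$, and put $Z_0=\Psi(\Psi+t)$. We obtain
$$(\nu a_{Z_0}-a_{\nu Z_0})\,\kappa X=0.$$
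By (3.4), the first factor equals $\tau(\Psi'Z_0)\nu=(7t^3-\tau_3)\nu=3\omega\nu$. By (3.5), $\kappa X=(3\Psi-4t)X$. Finally, $\omega$ is invertible and $\nu U=0$. ∎

## 4. Adjoining an $\mathfrak{sl}_2$-triple

### 4.1. Good points

We normalize $\alpha=-2$, so that $t=\beta+\gamma-2$. Put
$$v=2t-4,\qquad d=\frac{(t+1)(2t-\beta)(2t-\gamma)}{\beta\gamma},\qquad c_\beta=\frac{(\gamma-1)(t-\frac32\beta)}{\gamma-\beta},$$
and define $c_\gamma$ symmetrically. One checks that
$$c_\beta+c_\gamma=t-\tfrac32,\qquad \beta c_\beta+\gamma c_\gamma=\tfrac32\beta\gamma-\tfrac t2-3,\qquad \frac{vc_\beta}\beta+\frac{vc_\gamma}\gamma=d-3-2v.\tag{4.0}$$
We consider five lines in the $(\beta,\gamma)$-plane.

| line | equation | lies over | $vc_\gamma/\gamma$ |
|---|---|---|---|
| (sl) | $\beta=2$ | $P_{sl}=0$ | $1$ |
| (so) | $\beta=4$ | $P_{osp}=0$ | $3$ |
| (sp) | $\beta=1$ | $P_{osp}=0$ | $0$ |
| (D) | $t=0$ | $t=0$ | $3$ |
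| (exc) | $\gamma=2\beta-4$ | $P_{exc}=0$ | $0$ |

**Definition 4.1.** A closed or generic point of one of these lines is *good* if the following hold at that point.

(a) None of $2t$, $\beta/2$, $\gamma/2$, $t-\beta/2$, $t-\gamma/2$ is a negative integer.

(b) The functions $\omega$, $v$, $\beta-\gamma$, $\gamma-2$, $\gamma-4$, $c_\beta$ and $\theta(\theta-2t)(3\theta-4t)$, for $\theta=\beta,\gamma$, are nonzero. On (D) we require this also with $\beta$ and $\gamma$ exchanged. On the other lines we require $t\neq0$.

Condition (b) excludes finitely many points, and the generic points are good.

For Sections 4 and 5 and Appendix A, fix a good point. Let $\mathbb K$ be the local ring of the line at this point. Put $R=\Lambda[\omega^{-1}]\otimes_S\mathbb K$, and take the above value of $d$. Then $p(2t)+rd=0$, so every $Y\in\mathcal J$ kills the identity matrix.

Let
$$q(x)=x(x-2t)(3x-4t)(x-\beta)(x-\gamma).$$
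By (a), $q(-2)$ is a unit. So Proposition 3.3 gives
$$\mathsf{Sym}=\ker(\Psi+2)\oplus\mathsf{Sym}',\qquad \mathsf{Sym}'=\operatorname{im}(\Psi+2)=\ker q(\Psi).$$

### 4.2. The cone of extremal elements

Let $\mathcal A=\bigoplus\mathcal A_k$ be the algebra of polynomials in a variable $e\in\mathfrak g$, modulo the quadrics $(e,Me)$ for $M\in\mathsf{Sym}'$. These relations say that $e$ is *extremal*:
$$\mathrm{ad}_e^2=-2\,e\otimes e.$$
They include $(e,e)=0$. Expanding $\mathrm{ad}_e^2[y,x]$ gives
$$[[e,y],[e,x]]=(e,y)[e,x]-(e,x)[e,y]-([e,y],x)e.\tag{4.1}$$
Since $[\mathrm{ad}_y,e\otimes e]$ lies in $\ker(\Psi+2)$, we also have
$$[e,Me]=0\qquad\text{for }M\in\mathsf{Sym}'.\tag{4.2}$$

**Proposition 4.2.** *For every $k$ there is a self-adjoint idempotent $\Pi_k$ on $\mathfrak g^{\otimes k}$ with the same kernel as $\mathfrak g^{\otimes k}\to\mathcal A_k$. For $k\geq1$, the partial trace of $\Pi_{k+1}$ over the last factor is $\lambda_k\Pi_k$, where*
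$$\lambda_k=\frac{(t+k-1)(t+2k+1)(2k+2t-\beta)(2k+2t-\gamma)}{(k+1)(t+2k-1)(2k+\beta)(2k+\gamma)}.\tag{4.3}$$
*Moreover $\Pi_2\in\mathcal E$, and $\tau(\Pi_2)$ is a unit.*

*Proof.* We construct $\Pi_k$ here. The traces are computed in Appendix A.

Let $L^i$ be the derivation of $\mathcal A$ with $L^ie=[b^i,e]$. For $G\in\mathcal A$ and $u\in\mathcal A\otimes\mathfrak g$, put
$$\partial G=\sum b_iL^iG=[e,\nabla G],\qquad Bu=\sum[b_i,L^iu],$$
$$\operatorname{div}u=\sum(b_i,L^iu),\qquad m(u)=(e,u).$$
Here $\nabla G$ is the gradient of any lift of $G$ to the symmetric algebra. Then
$$B(Gu)=G\,Bu+[\partial G,u],\qquad B(Me)=\Psi(M)e,\qquad[\partial G,e]=2\deg(G)\,Ge.$$
It follows that $mB=-2k\,m$ on $\mathcal A_k\otimes\mathfrak g$.

The kernel of $m\colon\mathcal A_k\otimes\mathfrak g\to\mathcal A_{k+1}$ is $\mathcal N=\mathcal A_{k-1}(\mathsf{Skew}\oplus\mathsf{Sym}')e$. Filter it by
$$\mathcal N^1=\mathcal A_{k-1}e,\qquad\mathcal N^2=\mathcal N^1+\partial\mathcal A_k,$$
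$$\mathcal N^3=\mathcal N^2+[e,\mathcal A_{k-1}\otimes\mathfrak g],\qquad\mathcal N^4=\mathcal N^3+\mathcal A_{k-1}\mathsf{Sym}'e.$$
We compute $B$ on the successive quotients.

- On $\mathcal N^1$ it acts by $2t+2k-2$.
- On $\partial\mathcal A_k$ it acts by $t$, since $B\partial G=\frac12\sum[b_i,b_j]\,[L^i,L^j]G=t\,\partial G$.
- On $\mathcal N^3/\mathcal N^2$ it acts by $t+k$. Indeed, for $u$ of degree $k-1$, identity (4.1) gives
$$B[e,u]=(t+k)[e,u]-\partial m(u)-(\operatorname{div}u)e.\tag{4.4}$$
- On $\mathcal N^4/\mathcal N^3$ it satisfies $q(B)=0$. Indeed, (4.2) gives $B(GMe)=G\Psi(M)e+[e,[\nabla G,Me]]$.
- On $\mathcal N/\mathcal N^4$ it acts by $1-k$. To see this, evaluate $(\Psi+2)(a\otimes b+b\otimes a)$ on $e$. This gives $[a,[b,e]]\equiv-(b,e)a-(a,e)b$ modulo $\mathcal N^4$, also for polynomial $a,b$ of total degree $k-1$. Take $a=Me$ with $M$ skew, and $b=\nabla G$. Then $[\partial G,Me]\equiv(1-k)GMe$, while $G\Psi(M)e\in\mathcal N^3$ by (3.1).

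So a polynomial in $B$ kills $\mathcal N$, and by (a) its value at $-2k$ is a unit. Normalize it to a polynomial $F_k$ with $F_k(-2k)=1$. Then $F_k(B)$ is an idempotent with kernel $\mathcal N$.

The operator $B$ lifts to the self-adjoint operator $\tilde B=\sum_{j\le k}\Psi_{j,k+1}$ on $\mathfrak g^{\otimes(k+1)}$. This commutes with $\Pi_k\otimes1$, by equivariance of $\Pi_k$. Starting from $\Pi_1=1$, we put $\Pi_{k+1}=F_k(\tilde B)(\Pi_k\otimes1)$. ∎

Now take two copies of $\mathcal A$, with variables $e$ and $f$. Put
$$z=(e,f),\qquad h=[e,f],\qquad \mathcal O=(\mathcal A\otimes\mathcal A)/(z-1).$$

**Corollary 4.3.** *Base change to $\mathcal O$ is injective on $R$. Except in case (D), the unit $\mathbf 1\to\mathcal O$ has a retraction $\int$.*

*Proof.* Grade $\mathcal O$ by the difference of the degrees in $e$ and $f$. Its degree zero part is the colimit of the $\mathcal A_k\otimes\mathcal A_k$ under multiplication by $z$. Identify $\mathcal A_k$ with the self-dual object $\operatorname{im}\Pi_k$. Then $z^k$ corresponds to $\Pi_k$, and multiplication by $z$ multiplies the pairing $\mathcal A_k\otimes\mathcal A_k\to\mathbf 1$ by $\lambda_k$.

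By (a), $\lambda_k$ is a unit for $k\ge2$. If $c\in R$ vanishes in $\mathcal O$, then $c\,\Pi_k=0$ for large $k$. Partial traces give $c\,\Pi_2=0$. Hence $c\,\tau(\Pi_2)=0$, and $c=0$.

Except in case (D), $\dim\mathcal A_k=d\lambda_1\cdots\lambda_{k-1}$ is a unit. The pairings divided by these dimensions define $\int$. ∎

For $Y\in\mathcal E$, define an operator on $\mathfrak g$ with coefficients in $\mathcal A_1\otimes\mathcal A_1$ by
$$Q_Yx=Y(x\otimes f+f\otimes x)e.$$

**Lemma 4.4.** *Let $Y\in\mathcal J$. Then $[e,Q_Yx]=0$, $(f,Q_Yx)=(h,Q_Yx)=0$ and $\operatorname{tr}Q_Y=\operatorname{tr}(\mathrm{ad}_hQ_Y)=0$.*

*Proof.* The operator $Y$ takes values in $\mathsf{Sym}'$. So (4.2) gives $[e,Q_Yx]=0$, and hence $(h,Q_Yx)=0$. The other three quantities are, up to sign, matrix coefficients of $\mathsf CY(f\otimes f)$, of $\mathsf CY(1)$ and of $2Y^\times(\mathrm{ad}_h)$. They vanish because $\mathsf CY\in\mathcal J$ and $\tau(Y)=0$. ∎

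## 5. The centralizer of the triple

In this section we work over $\mathcal O$. Here $(e,h,f)$ is an $\mathfrak{sl}_2$-triple, and $\mathrm{ad}_e^2=\mathrm{ad}_f^2=0$ on its orthogonal complement. Hence
$$\mathfrak g=\mathfrak{sl}_2\oplus\mathfrak h\oplus(\mathbb Q^2\otimes V),$$
where $\mathfrak h$ is the centralizer and $V=\mathfrak g_1$ is the part of $\mathrm{ad}_h$-weight one. The bracket $V\otimes V\to\mathfrak g_2$ is a symplectic self-duality, and $\mathfrak h$ preserves it. From $\operatorname{tr}\mathrm{ad}_h^2=4t$ we get $\dim V=v$.

### 5.1. The basic relation

Below, $\operatorname{End}$ denotes the internal endomorphism algebra, and $N^*$ is the symplectic adjoint of $N\in\operatorname{End}V$. Products of elements of $\mathfrak h$ are taken in $\operatorname{End}V$. Let $y_i,y^i$ be dual bases of $\mathfrak h$, and put $\mu(N)=\sum y_i\operatorname{tr}(y^iN)$.

Extend $N$ to a skew operator on $\mathfrak g_1\oplus\mathfrak g_{-1}$, apply (3.1), and restrict to $\mathfrak g_1$. The triple contributes $\frac12N-N^*$ on the left and $\frac12\operatorname{tr}N$ on the right. Thus
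$$\sum y_iNy^i=\mu(N)+\tfrac12\operatorname{tr}N-\tfrac12N+N^*.\tag{5.1}$$
In particular $\sum y_iy^i=t-\frac32$. The Casimir operator of $\mathfrak h$ on $\operatorname{End}V$ is therefore
$$\operatorname{Cas}N=\begin{cases}vN-\operatorname{tr}N&\text{if }N^*=N,\\ 2tN-2\mu(N)&\text{if }N^*=-N.\end{cases}\tag{5.2}$$
Define the equivariant operator $T$ on $\mathfrak h$ by $(Tx,y)=\operatorname{tr}_V(xy)$.

**Lemma 5.1.** *There is an orthogonal decomposition into ideals $\mathfrak h=\mathfrak h_\beta\oplus\mathfrak h_\gamma\oplus\mathfrak h_0$ with the following properties. For $\theta=\beta,\gamma$, the operator $T$ acts on $\mathfrak h_\theta$ by $\theta$, one has $\dim\mathfrak h_\theta=vc_\theta/\theta$, and the Casimir element of $\mathfrak h_\theta$ acts on $V$ by $c_\theta$. The ideal $\mathfrak h_0$ has dimension zero and acts trivially on $V$.*

*Proof.* Let $M\in\mathsf{Sym}'$ have weight $-2$, so that $Me\in\mathfrak h$. For $y\in\mathfrak g_{-1}$, apply (4.2) to $[\mathrm{ad}_y,M]$. This gives $M[e,y]=[Me,y]$. Hence, for $x\in\mathfrak h$,
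$$(x,\Psi(M)e)=\operatorname{tr}(M\,\mathrm{ad}_e\mathrm{ad}_x)=(x,T(Me)).$$
Since $Q_{\Psi+2}=2$ on $\mathfrak h$, it follows that $Q_{(\Psi+2)\phi(\Psi)}=2\phi(T)$ on $\mathfrak h$ for every polynomial $\phi$. So $q(T)=0$. By (b), this splits $\mathfrak h$ into the eigenspaces for $\beta$ and $\gamma$ and a complement $\mathfrak h_0$. On $\mathfrak h_0$ the operator $(T-\beta)(T-\gamma)$ is invertible.

For $Y=\phi(\Psi)X$, the operator $Q_Y$ preserves weights and takes values in $\ker\mathrm{ad}_e=\mathfrak h\oplus\mathfrak g_1\oplus\mathfrak g_2$. By Lemma 4.4, its trace on each of these three summands is zero. On $\mathfrak h$ it equals $2\phi(T)(T-\beta)(T-\gamma)$. So every polynomial in $T$ has trace zero on $\mathfrak h_0$.

Now $\dim\mathfrak h=d-3-2v$ and $\operatorname{tr}T=v(t-\frac32)$. Comparing with (4.0) gives the dimensions. The Casimir element of $\mathfrak h_\theta$ acts on $V$ by a self-adjoint operator commuting with $\mathfrak h$. By (5.2) it is a scalar, and its trace shows that the scalar is $c_\theta$.

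Finally, let $x\in\mathfrak h_0$ and $y\in\mathfrak h_\beta$. Then $xy$ is self-adjoint and traceless. Since the two ideals commute, (5.2) gives
$$v\,xy=\operatorname{Cas}(xy)=(4t-2\beta)xy-2(Tx)y.$$
This says $((T-\gamma)x)y=0$. Hence $\mathfrak h_0\mathfrak h_\beta=0$ in $\operatorname{End}V$. As $c_\beta$ is a unit, $\mathfrak h_0$ acts trivially. ∎

It follows that $\mathfrak h_0$ is an ideal of $\mathfrak g$. Write $\mathfrak g=\mathfrak g'\oplus\mathfrak h_0$ and $\mathfrak k=\mathfrak h_\beta\oplus\mathfrak h_\gamma$. Since $T$ is invertible on $\mathfrak k$, the object $\mathfrak k$ is a direct summand of $\mathfrak{sp}(V)$.

The metric Lie algebra $\mathfrak g'$ is determined by $V$ and the tensor
$$\Omega=\sum y_i\otimes y^i\in(\operatorname{End}V)^{\otimes2}.$$
Indeed, $\mathfrak k$ is the image of $\Omega$, the form on $\mathfrak k$ is inverse to $\Omega$, and the bracket on $\mathbb Q^2\otimes V$ is adjoint to the action of $\mathfrak{sl}_2\oplus\mathfrak k$.

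**Lemma 5.2.** *A self-adjoint $N\in\operatorname{End}V$ that commutes with $\mathfrak h_\beta$ is a scalar.*

*Proof.* We may assume $\operatorname{tr}N=0$. Let $y\in\mathfrak h_\beta$. We claim that $\mu(yN)=0$.

By (5.2), $\operatorname{Cas}y=2(\gamma-2)y$, so $y\in[\mathfrak h_\beta,\mathfrak h_\beta]$. Hence $\operatorname{tr}(xyN)=0$ for $x\in\mathfrak h_\gamma$. Likewise $\operatorname{Cas}N=vN$, so $N\in[\mathfrak h_\gamma,\operatorname{End}V]$. Hence $\operatorname{tr}(xyN)=0$ for $x\in\mathfrak h_\beta$. This proves the claim.

The operator $yN$ is skew, so
$$2t\,yN=\operatorname{Cas}(yN)=(2\gamma-4+v)\,yN.$$
Thus $(\gamma-4)yN=0$. As $\gamma-4$ and $c_\beta$ are units, $N=0$. ∎

In particular, $\mathfrak h_\gamma$ acts by Clifford multiplication. With $\epsilon=\gamma/v$,
$$xx'+x'x=2\epsilon(x,x')\qquad\text{for }x,x'\in\mathfrak h_\gamma.\tag{5.3}$$

**Lemma 5.3.** *Let $n=\dim\mathfrak h_\gamma\in\{0,1,3\}$. If $n=0$, then $\mathfrak h_\gamma=0$. In the other cases, the following holds after a faithful base change. For $n=1$, $\mathfrak h_\gamma$ is spanned by an element $u_1$ with $u_1^2=1$. For $n=3$, it is spanned by $u_1,u_2,u_1u_2$, where $u_1,u_2$ anticommute and have square $1$.*

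*Proof.* Let $w_i,w^i$ be dual bases of $\mathfrak h_\gamma$. From (5.3),
$$\sum w_ixw^i=\epsilon(2-n)x,\qquad\sum w_i[x,x']w^i=\epsilon(n-4)[x,x'].$$
The first formula also applies to $[x,x']$, so $(n-3)[x,x']=0$. It also gives $\operatorname{Cas}x=4\epsilon(n-1)x$. For $n=0$, the algebra $\mathfrak h_\gamma$ is therefore both abelian and perfect, hence zero.

Let $H$ be an object with a symmetric self-duality whose dimension is a positive integer. The unit of $\operatorname{Sym}(H)/((u,u)-\epsilon^{-1})$ has a retraction, given by the usual average over a sphere. In degree $2j$ this is $G\mapsto\epsilon^{-j}\Box^jG/\Box^j(u,u)^j$, where $\Box$ is the Laplacian. So we may faithfully adjoin $u_1\in\mathfrak h_\gamma$ with $u_1^2=1$. For $n=3$ we may then adjoin $u_2\in u_1^\perp$ with $u_2^2=1$.

For $n=1$, an element orthogonal to $u_1$ both commutes and anticommutes with $u_1$. For $n=3$, we have $u_1u_2=\frac12[u_1,u_2]\in\mathfrak h_\gamma$, and an element orthogonal to $u_1,u_2,u_1u_2$ anticommutes with all three. In either case the element is zero. ∎

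### 5.2. The classical lines

**Proposition 5.4.** *In cases (sl), (so) and (sp), after a faithful base change, $\mathfrak g'$ is isomorphic to $\mathfrak{sl}(H)$, $\mathfrak{so}(H)$ or $\mathfrak{sp}(H)$ with its standard form, for an object $H$ with $\dim H\in\mathbb K$.*

*In case (D), it is isomorphic to $\mathfrak{sl}_2^{\oplus3}\oplus((\mathbb Q^2)^{\otimes3}\otimes L)$, with structure constants in $\mathbb K$. Here $L$ is an odd line: $L^{\otimes2}\cong\mathbf 1$, with symmetry $-1$.*

*Proof.* Each model below contains a long root triple in its upper left corner. It satisfies (5.1) and is determined by its pair $(V,\Omega)$. So it suffices to compare these pairs.

*(sl).* The eigenspaces of $u_1$ give $V=W\oplus W^*$, and $\mathfrak k\subset\mathfrak{gl}(W)$. Apply (5.1) to the self-adjoint extension of $N\in\operatorname{End}W$. This gives $\sum y_iNy^i=\operatorname{tr}N+\frac12N$, which determines $\Omega$. The same holds for $\mathfrak{sl}(\mathbf 1^2\oplus W)$.

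*(so).* The elements $u_1,u_2$ generate the algebra of $2\times2$ matrices. So $V=\mathbb Q^2\otimes W$, where $W$ is orthogonal, $\mathfrak h_\gamma=\mathfrak{sl}_2$ and $\mathfrak h_\beta\subset\mathfrak{so}(W)$. The $\mathfrak h_\gamma$-part of $\Omega$ is determined by $\epsilon=\frac12$.

Apply (5.1) to $1\otimes N$ for symmetric $N\in\operatorname{End}W$, and to $u_1\otimes N$ for skew $N$. These operators are self-adjoint, so $\mu$ vanishes on them. This determines the $\mathfrak h_\beta$-part of $\Omega$. The same holds for $\mathfrak{so}(\mathbf 1^4\oplus W)$.

*(sp).* Here $\mathfrak k=\mathfrak h_\beta$ and $T=1$. Let $N\in\mathfrak{sp}(V)$ be orthogonal to $\mathfrak k$. Then $\mu(Ny_j)=0$ and $\operatorname{tr}(Ny_j)=0$, so (5.1) gives
$$\sum_i y_iNy_jy^i=y_jN-\tfrac12Ny_j.$$
Multiply on the right by $y^j$, sum, and use (5.1) again. The left side becomes $\frac34N$, and the right side becomes $-\frac12(t+\frac32)N$. So $(t+3)N=0$, and $N=0$ by (a). Thus $\mathfrak k=\mathfrak{sp}(V)$ and $\mathfrak g'=\mathfrak{sp}(\mathbf 1^2\oplus V)$.

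*(D).* Lemmas 5.2 and 5.3 also apply with $\beta$ and $\gamma$ exchanged. So both ideals are $\mathfrak{sl}_2$, with forms given by (5.3). We get $V=\mathbb Q^2\otimes\mathbb Q^2\otimes L$, with $L$ symplectic of dimension $-1$. Apply Lemma 5.2 to $N$ for self-adjoint $N\in\operatorname{End}L$, and to $u_1\otimes N$ for skew $N$. This shows $\operatorname{End}L=\mathbf 1$, so $L$ is an odd line. ∎

### 5.3. The exceptional line

**Proposition 5.5.** *At the generic point of (exc), one has $R=0$.*

*Proof.* Write $\mathbb K=\mathbb Q(a)$, $\beta=a+4$ and $\gamma=2a+4$. By Lemma 5.3, $\mathfrak k=\mathfrak h_\beta$. Its Casimir operator is $2t'$, where $t'=t-\beta=2a+2$. Its dimension is $3(3a+4)(2a+3)/(a+4)$. In this proof, $\Psi$, $U$ and $\mathrm{ad}$ refer to $\mathfrak k$.

For $x,y\in\mathfrak k$ we have
$$\beta\operatorname{tr}_{\mathfrak k}(\mathrm{ad}_x^2\mathrm{ad}_y^2)=\sum\operatorname{tr}_V\big(y^i\,[x,[x,[y,[y,y_i]]]]\big).$$
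Expand the commutators into 16 terms and use (5.1). Put $g=\operatorname{tr}_V(x^2y^2)$ and $j=(y,\mathrm{ad}_x^2y)$. Then $\operatorname{tr}_V(xyxy)=g-\frac\beta2j$, $\mu(x)=\beta x$ and $\mu(xy)=\frac\beta2[x,y]$. The four terms of (5.1) contribute, in order,
$$-8\beta g+\beta^2j,\qquad vg+\beta^2(x,x)(y,y)+2\beta^2(x,y)^2,\qquad0,\qquad16g-2\beta j.$$
Define $\rho\colon S^2\mathfrak k\to\operatorname{End}V$ by $\rho(x\otimes x)=x^2$. The result reads
$$(\Psi+2)(\Psi-\beta)=\beta U+\beta^{-1}(16+v-8\beta)\,\rho^*\rho.$$
By (5.2),
$$\rho\Psi(x\otimes x)=2t'x^2-\tfrac12\operatorname{Cas}(x^2)=a\,x^2+\tfrac\beta2(x,x).$$
Hence $(\Psi+2)(\Psi-\beta)(\Psi-a)$ is a scalar multiple of $U$. Evaluating on the identity matrix shows that the scalar is $2a(a+4)$.

So the analogue of $X$ for the parameters $(-2,a+4,a)$ vanishes on $\mathfrak k$. Multiply this identity by $\Psi^n$, take the crossing, and evaluate on $\mathrm{ad}_x$. By (2.1) and induction, inserting $\varphi(\tau_n)$ multiplies the bracket of $\mathfrak k$ by $\tau_n(-2,a+4,a)$. The same then holds for every element of $S_0$.

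The value of $t\omega P_{sl}P_{osp}P_{exc}$ at $(-2,a+4,a)$ is nonzero in $\mathbb Q(a)$. By Theorem 2.1(3), the bracket of $\mathfrak k$ vanishes. Hence the unit $2t'\dim\mathfrak k$ is zero in $\mathcal O$. Corollary 4.3 gives $R=0$. ∎

## 6. The proof of Theorems 1.1 and 1.2

### 6.1. The local statement

**Proposition 6.1.** *At a good point of (sl), (so), (sp) or (D), the map $\mathbb K\to R$ is onto. In the first three cases, every $D$ as in Theorem 1.2 vanishes in $F(n)\otimes_\Lambda R$.*

*Proof.* The value of a graph on $\mathfrak{gl}(H)$ or $\mathfrak{so}(H)$ is given by the usual expansion into surfaces [BN]. It is a combination of products of traces, with coefficients polynomial in $\dim H$. These products are linearly independent for $H=\mathbb Q^N$ and large $N$. So an identity that holds for all $N$ holds for every $H$. This covers the ideal $\mathfrak{sl}(H)$. It also covers $\mathfrak{sp}(H)$, which becomes orthogonal after tensoring $H$ with an odd line.

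Let $\lambda\in\Lambda$. By Proposition 5.4, its value on $(e,f,h)$ lies in $\mathbb K$. In $\mathcal D$ this value is twice the image of $\lambda$ in $R$. All base changes were injective on $R$, so the first claim follows.

For the second claim, let $\pi$ be the projection of $\mathfrak g$ onto $\mathfrak g'$, defined over $\mathcal O$. By Proposition 5.4, $D$ vanishes on $\mathfrak g'$. Since $D$ is connected and $\mathfrak g=\mathfrak g'\oplus\mathfrak h_0$ is a sum of orthogonal ideals,
$$D(\pi a_1,a_2,\dots,a_n)=D(\pi a_1,\dots,\pi a_n)=0.$$
Apply $\int$. The endomorphism $\int\pi$ is a scalar by Lemma 2.2, and its trace is $\dim\mathfrak g'=d$. As $d$ is a unit, $\int\pi=1$. So $D=0$ in $\mathcal D$, and Lemma 2.2 finishes the proof. ∎

### 6.2. Passing to a single localization

**Lemma 6.2.** *All but finitely many points of the curve $tP_{sl}P_{osp}=0$ in $\operatorname{Proj}S$ are images of good points.*

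*Proof.* Only condition (a) needs attention.

On (sl), the triples $(-2,2,N)$ and $(-2,2,-N)$ have the same image. The first violates (a) only for rational $N\le0$.

The triples $(-2,4,N-4)$ on (so) and $(-2,1,2-N/2)$ on (sp) have the same image. The first violates (a) only for rational $N<4$, and the second only for integers $N>0$.

On $t=0$, choose a complex representative and rescale a coordinate of largest absolute value to $-2$. Then $|\beta|,|\gamma|\le2$, and (a) fails only if $\beta$ is an even integer. ∎

*Proof of Theorems 1.1 and 1.2.* Let $\ell$ be one of the five lines, lying over the curve $P=0$. The scaling map
$$\mathbb G_m\times\ell\to\operatorname{Spec}S/(P)$$
is equivariant and dominant. So it is flat away from finitely many orbits. The pullback of a graded module $M$ is the constant extension of $M\otimes_S\mathbb Q[\ell]$.

Consider a point of $\ell$ outside these orbits, with local ring $\mathbb K$. Flat local homomorphisms are faithfully flat. Hence a homogeneous element of $M$ that vanishes in $M\otimes_S\mathbb K$ vanishes in the localizations of $M$ along the corresponding orbit.

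Let $Z\subset\operatorname{Proj}S$ be the union of the following finite sets:

- the points just excluded;
- the exceptions in Lemma 6.2;
- the pairwise intersections of the curves $t=0$, $P_{sl}=0$, $P_{osp}=0$ and $P_{exc}=0$;
- the support of the ring $\Lambda[\omega^{-1}]/(P_{exc})$, which is finite by Proposition 5.5.

Choose a homogeneous $\Delta\in\omega S$ that vanishes on $Z$ but on none of the four curves.

After inverting $\Delta$, the equations of the four curves are pairwise comaximal. By Theorem 2.1(3), the modules $\Lambda[\Delta^{-1}]$ and $F(n)[\Delta^{-1}]$ split into four factors, one for each curve. The factor for $P_{exc}$ is zero.

On each of the other three factors, the cokernel of $S[\Delta^{-1}]\to\Lambda[\Delta^{-1}]$ vanishes at every closed point, by Proposition 6.1. So this map is onto, and it kills $tP_{sl}P_{osp}$. Conversely, an element of its kernel vanishes on the three curves, by Theorem 2.1(4). Together with $H^{-3}(\mathsf{GC}_3)=F(0)\cong\Lambda$, taken loop order by loop order, this proves Theorem 1.1.

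In the same way, an element $D$ as in Theorem 1.2 vanishes in the factors for $P_{sl}$ and $P_{osp}$. The remaining factor is killed by $t$. This proves Theorem 1.2. ∎

## 7. Applications

*Proof of Corollary 1.3.* Since $F(1)=0$, we may assume that $n\ge3$ and that $D$ is homogeneous. On $\mathfrak{gl}_N$ or $\mathfrak{so}_N$, the element $D$ gives a polynomial of degree $n$. It is invariant under all automorphisms that preserve the form. A Chevalley involution acts by $-1$ on a Cartan subalgebra. So the polynomial vanishes on that subalgebra, and hence everywhere. Now apply Theorem 1.2. ∎

Theorem 1.1 also shows that Vogel's linear lower bound for $\dim\Lambda_n$, recorded in [Kn], is asymptotically sharp modulo torsion.

**Corollary 7.1.** *Let $I\subset\Lambda$ be the ideal of elements killed by a power of $\Delta$.*

1. *For every $\lambda\in\Lambda$, some $\Delta^m\lambda$ is a polynomial in $t,x_3,x_4,\dots$.*
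2. *The ideal $I$ is the common kernel of the characters of $\mathfrak{sl}_N$, $\mathfrak{so}_N$ and $D(2,1;\alpha)$. A homomorphism from $\Lambda$ to a field that does not kill $\Delta$ factors through the image of one of these characters.*
3. *One has $\dim(\Lambda/I)_n=\frac53n+O(1)$.*

*Proof.* The first two statements follow directly from Theorems 1.1 and 2.1(4). By the second, $\Lambda/I$ embeds into the product of the three polynomial rings of Theorem 2.1(4). In degree $n$ this product has dimension $\frac n2+n+\frac n6+O(1)$.

On the other hand, $\Lambda/I$ contains $\omega\cdot S/(tP_{sl}P_{osp})$. The relation has degree $10$, and $S$ has generators of degrees $1,2,3$. So this subspace has dimension $\frac{10}6n+O(1)$. ∎

## Appendix A. The partial traces

We finish the proof of Proposition 4.2.

### A.1. The case $k=1$

The idempotent $\Pi_2=q(\Psi)/q(-2)$ is congruent modulo $\mathcal J$ to
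$$-\frac{(\Psi-2t)(\Psi-\beta)(\Psi-\gamma)}{(2t+2)(2+\beta)(2+\gamma)}.$$
The values of $\tau_0,\dots,\tau_3$ give
$$\tau(\Pi_2)=-\frac{(t+3)(t+\beta)(t+\gamma)}{(t+1)(2+\beta)(2+\gamma)},$$
which is a unit. The partial trace of $\Pi_2$ is $\Pi_2^\times(1)$. Evaluating (3.3) on the identity matrix shows that it equals $-\frac t2\tau(\Pi_2)=\lambda_1$.

### A.2. The case $k\ge2$

We compute in $\mathcal A\otimes\mathcal A$, without inverting $z$. A *kernel* is an operator on $\mathfrak g$ with coefficients in $\mathcal A_k\otimes\mathcal A_k$. An expression of lower bidegree stands for its product with the appropriate power of $z$. The operator $B$ acts on the values of a kernel, through the variable $e$.

Let $I$ be the identity kernel. Since $z^k$ is the copairing of $\mathcal A_k$, we must show that $\operatorname{tr}F_k(B)I=\lambda_k$. For $Y\in\mathcal E$ we have
$$BQ_Y=Q_{\Psi Y}+(k-1)\,\mathrm{ad}_hQ_Y.\tag{A.1}$$

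*Step 1: the terms from $\mathcal J$ do not contribute.* Call a kernel *null* if it is a combination of the $Q_Y$ and $\mathrm{ad}_hQ_Y$ with $Y\in\mathcal J$. Null kernels are traceless by Lemma 4.4.

They are also stable under $B$. Indeed, $\mathrm{ad}_hQ_Yx=[e,u]$, where $u=z^{k-2}[f,Q_Yx]$. Here $m(u)$ is a multiple of $(h,Q_Yx)$, and $\operatorname{div}u$ is a combination of $(f,Q_Yx)$ and $(f,Q_{\Psi Y}x)$. Both vanish by Lemma 4.4. So $\mathrm{ad}_hQ_Y$ is an eigenvector of $B$, by (4.4). From now on we work modulo null kernels.

*Step 2: seven kernels.* Put
$$E_2=e\otimes f,\qquad E_{-2}=f\otimes e,\qquad E_0=\tfrac12h\otimes h,$$
$$E_1=\mathrm{ad}_e\mathrm{ad}_f-2E_2-2E_0,\qquad E_{-1}=\mathrm{ad}_f\mathrm{ad}_e-2E_{-2}-2E_0.$$
Let $b=2+t/3$ and $W=(\Psi+2)(\Psi-b)-bU$. Then $\mathsf CW=2W$, so the form $W$ is totally symmetric. It kills $e\otimes e$ and $f\otimes f$. Hence $\mathrm{ad}_eQ_W=\mathrm{ad}_fQ_W=0$.

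Let $\theta$ run over $\beta,\gamma$, used as formal labels. Define $E_\beta$ and $E_\gamma$ by
$$\sum_\theta E_\theta=I-\sum_{j=-2}^2E_j,\qquad\sum_\theta(\theta-b)E_\theta=\tfrac12Q_W.$$
The trace of $\frac12Q_W$ is the scalar $W(1)=\frac{10}3t^2-b(d+2)$. Using (4.0) we find
$$\operatorname{tr}E_{\pm2}=\operatorname{tr}E_0=1,\qquad\operatorname{tr}E_{\pm1}=v,\qquad\operatorname{tr}E_\theta=vc_\theta/\theta.$$

*Step 3: the action of $B$.* By (4.1) and its analogue for $f$,
$$\mathrm{ad}_h\mathrm{ad}_e\mathrm{ad}_f=E_1+4E_2,\qquad\mathrm{ad}_h\mathrm{ad}_f\mathrm{ad}_e=-E_{-1}-4E_{-2}.$$
Put $Q^j=Q_{(\Psi+2)\Psi^j}$. The definitions, together with $Q_U=2E_2$ and $Q_X\equiv0$, give
$$Q^0=2\sum E_\theta+3E_1+4E_2,\qquad \mathrm{ad}_hQ^0=3E_1+8E_2,$$
$$Q^1=2\sum\theta E_\theta+(t+6)(E_1+2E_2),\qquad Q^2\equiv(t+2)Q^1-\beta\gamma(Q^0-4E_2).$$
We claim that
$$\begin{aligned}
BE_{-2}&=-2kE_{-2}-E_{-1}-2E_0,\\
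BE_{-1}&=(1-k)E_{-1}-\textstyle\sum\theta E_\theta-(t-2)E_0-E_1,\\
BE_\theta&\equiv\theta E_\theta-c_\theta E_1,\\
BE_0&=tE_0-\tfrac12E_1-2E_2,\\
BE_1&=(t+k)E_1-vE_2,\\
BE_2&=(2t+2k-2)E_2.
\end{aligned}$$
The rows for $E_{\pm2}$, $E_0$ and $E_1$ follow from the rules for $B(Gu)$ and $B(Me)$ in Section 4.2, with $\partial z=h$. The rows for $E_\theta$ follow from (A.1) for $Y=\Psi+2$ and $Y=W$, using (4.0). The row for $E_{-1}$ then follows from $BI=k\,\mathrm{ad}_h$.

*Step 4: the trace.* This system is triangular. The polynomial $F_k$ is divisible by the characteristic polynomial of its last six rows. So $F_k(B)I$ is congruent to the eigenvector for $-2k$ in which $E_{-2}$ has coefficient $1$. Write this eigenvector as $(k+1)^{-1}\sum\phi_iE_i$.

Put
$$\sigma=\frac{t+2k+1}{(2k+\beta)(2k+\gamma)}.$$
By (4.0), $\frac32+\sum_\theta\frac{c_\theta}{\theta+2k}=(t+3k)\sigma$. Solving successively, we obtain
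$$\phi_{-2}=k+1,\qquad\phi_{-1}=\phi_0=1,\qquad\phi_\theta=\frac\theta{\theta+2k},$$
$$\phi_1=1-2k\sigma,\qquad\phi_2=\frac{t-1-kv\sigma}{t+2k-1}.$$
Therefore
$$\begin{aligned}\sum\phi_i\operatorname{tr}E_i&=(t+k)(1+v\sigma)+\frac{t-1-kv\sigma}{t+2k-1}\\&=\frac{(t+k-1)(t+2k+1)}{t+2k-1}\left(1+\frac{v(t+2k)}{(2k+\beta)(2k+\gamma)}\right)=(k+1)\lambda_k.\end{aligned}$$
This proves (4.3). ∎
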